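\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
{\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}}
\newcommand{\Cb}{\mathbb C}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Pet}{\operatorname{Pet}}
\newcommand{\cO}{\mathcal O}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\dd}{\partial\bar\partial}
\allowdisplaybreaks

\title{On Special Values of Selberg Zeta Functions\\ Twisted by Rigid Local Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We evaluate the twisted Selberg zeta function at $s=1$, relative to the untwisted one, for every rigid irreducible unitary representation of a cocompact Fuchsian group of genus zero. The answer involves a Petersson determinant and a product of Barnes $G$-functions over a finite set of Kac--Moody roots. For hypergeometric representations of triangle groups, including those with infinite image, it is a closed formula.

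\smallskip\noindent
\emph{Key words:} Selberg zeta function; analytic torsion; rigid local systems; middle convolution
\end{abstract}

\section{Introduction}

The aim of this paper is to compute the value at $s=1$ of the Selberg zeta function
\[
Z(s,\rho)=\prod_{P}\prod_{k\ge0}\det\big(1-\rho(P)e^{-(s+k)l(P)}\big)
\]
for non-abelian unitary representations $\rho$ of cocompact Fuchsian groups. Here $P$ runs over the primitive hyperbolic conjugacy classes and $l(P)$ is the length of the corresponding geodesic. We write $Z(s)$ when $\rho$ is trivial. Up to explicit factors, $Z(1,\rho)$ is the determinant of the twisted Laplacian, that is, the holomorphic analytic torsion of Ray and Singer \cite{RS,JSS}. The problem of evaluating it goes back to \cite{RS}. It asks for an analog of the class number formula and of Kronecker's limit formulas.

The available results fall into three groups:
\begin{itemize}\itemsep=0pt
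\item \emph{Characters.} On an elliptic curve the torsion of a flat line bundle is given by a theta function \cite{RS}. The question of Ray and Singer about higher genus was answered in \cite{Jo}.
\item \emph{The trivial representation.} Freixas i Montplet and von Pippich \cite{FP} computed $Z'(1)$ for the modular group. Kalvin \cite{Ka1} found the determinant for spheres with three cone points, which gives $Z'(1)$ for all cocompact triangle groups. Using the Artin formalism, he recently obtained closed formulas for the Bolza surface and the Klein quartic \cite{Ka2}.
\item \emph{Non-abelian representations.} Here the known formulas describe the variation of the torsion with the moduli, see \cite{Fay,TZ}. The extension of the exact results to flat unitary bundles is proposed in \cite{FP}. To our knowledge, no value $Z(1,\rho)$ has been computed for a representation that cannot be reduced to characters by the Artin formalism.
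\end{itemize}

We solve the problem for all rigid representations of cocompact groups of genus zero, in any rank and with any number of elliptic points. Such a representation is the monodromy of a Fuchsian system with residues $A_j$ at the elliptic points $z_j$. The main result (Theorem~\ref{thmZ}) reads
\[
Z(1,\rho)=\left(\frac{4\pi Z'(1)}{\Area}\right)^{N}\Pet\cdot\,\mathcal B\,\prod_{i<j}|z_i-z_j|^{2\Tr A_iA_j}\times(\text{explicit local factors}).
\]
Here $N$ is the rank, $\Pet$ is a Petersson determinant of automorphic forms of weight two, and $\mathcal B$ is a finite product of Barnes $G$-functions. The factor $\Pet$ is absent when there are no such forms. This gives closed formulas for all unitary hypergeometric representations of cocompact triangle groups, and for the two representations of the $(2,3,7)$ group with dense image in $\mathrm{SO}(3)$ (Section~\ref{sechyp}). Groups with cusps and non-rigid representations are not treated.

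The proof has two parts. In Section~\ref{secdet} we reduce the determinant to the Wess--Zumino--Witten (WZW) action of the flat metric, in the spirit of Polyakov and Wiegmann \cite{PW}. A regularized action of this kind was studied by Meneses and Takhtajan \cite{MT}. The local constants at the elliptic points are found in Appendix~\ref{app}. The action itself is computed in Sections~\ref{secrig}--\ref{secwzw}. We differentiate it with respect to the exponents, as was done for the Liouville action in \cite{ZZ,Ka1}, and follow the derivative through Katz's algorithm \cite{Katz,DR}. For this the middle convolution is applied to single-valued solutions, as an integral over the complex plane.

Holomorphic connection coefficients of rigid equations were computed by middle convolution in \cite{Osh}, where similar sets of roots occur, and rigid systems were used in conformal field theory in \cite{BHS}. In the hypergeometric case, Barnes products of the same type normalize the semi-degenerate vertex operators of \cite{GIL}.

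\section{Rigid Fuchsian systems and single-valued solutions}\label{secrig}

Let $X$ be the Riemann sphere with orbifold points $z_1,\dots,z_n\in\Cb$, $n\ge3$, of orders $p_j\ge2$. Its orbifold fundamental group $\Lambda$ is generated by anti-clockwise loops $R_j$ with $R_j^{p_j}=R_1\cdots R_n=1$. Fix a non-trivial irreducible representation $\rho\colon\Lambda\to\mathrm U(N)$. Denote the distinct eigenvalues of $\rho(R_j)$ by $e^{2\pi i\vt_{jk}}$, with $0\le\vt_{jk}<1$ and $k=1,\dots,m_j$, and their multiplicities by $d_{jk}$. We assume throughout that $\rho$ is \emph{rigid}:
\begin{equation}\label{rig}
\sum_{j,k}d_{jk}^2-(n-2)N^2=2.
\end{equation}
Katz's theorem \cite[Theorem~1.1.2]{Katz} states that if an irreducible local system on a punctured sphere satisfies \eqref{rig}, then any local system with the same local conjugacy classes is isomorphic to it. An additional puncture with scalar monodromy does not affect \eqref{rig}.

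Let $\mathfrak Q$ be the lattice of integer arrays $\beta=(\beta_{jk})$ such that $|\beta|=\sum_k\beta_{jk}$ does not depend on $j$, with the form
\[
(\beta|\beta')=\sum_{j,k}\beta_{jk}\beta'_{jk}-(n-2)|\beta||\beta'|.
\]
Let $e_0$ be the array $(\delta_{k1})$. For $k<m_j$, let $e_{jk}$ have the entries $-1$ and $1$ in the positions $(j,k)$ and $(j,k+1)$, and zeros elsewhere. These are the simple roots of a Kac--Moody root system with a star-shaped diagram. The array $d=(d_{jk})$ is a positive real root \cite[Theorem~1.5]{CB2}. It is primitive, since $(d|d)=2$. Write $s_\beta$ for the reflection in a real root $\beta$, and introduce the finite set
\[
\mathcal R(d)=\{\beta\ \text{a positive real root}:\ s_d\beta=\beta-(d|\beta)d\ \text{is negative}\}.
\]

To an array of complex \emph{exponents} $\theta=(\theta_{jk})$ we attach the numbers
\[
\mu=\frac1N\sum_{j,k}d_{jk}\theta_{jk},\qquad x_\beta=|\beta|\mu-\sum_{j,k}\beta_{jk}\theta_{jk},
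\]
so that $x_d=0$. For an even function $\varphi$ with $\varphi(0)=0$, set
\begin{equation}\label{Sigma}
\Sigma_\varphi(d,\theta)=\frac12\sum_{\beta\in\mathcal R(d)}(d|\beta)\varphi(x_\beta)-\sum_j\sum_{k<l}d_{jl}\,\varphi(\theta_{jk}-\theta_{jl}).
\end{equation}
The involution $\beta\mapsto-s_d\beta$ of $\mathcal R(d)$ preserves $(d|\beta)$ and changes the sign of $x_\beta$. Hence for $\varphi(x)=\log|G(1+x)G(1-x)|$, where $G$ is the Barnes function, $\exp\Sigma_\varphi$ equals
\begin{equation}\label{Barnes}
\mathcal B(d,\theta)=\frac{\prod_{\beta\in\mathcal R(d)}|G(1+x_\beta)|^{(d|\beta)}}{\prod_j\prod_{k<l}|G(1+\theta_{jk}-\theta_{jl})G(1-\theta_{jk}+\theta_{jl})|^{d_{jl}}}.
\end{equation}

We use three operations $(d,\theta)\mapsto(\tilde d,\tilde\theta)$. Zero multiplicities are allowed from now on.
\begin{itemize}\itemsep=0pt
\item[(a)] The shift $\tilde\theta_{jk}=\theta_{jk}+\lambda_j$, $\tilde d=d$. It preserves every $x_\beta$.
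\item[(b)] The exchange of the positions $(j,k)$ and $(j,k+1)$ in both $d$ and $\theta$. Here we put $e=e_{jk}$.
\item[(c)] If all $\theta_{j1}=0$, the map $\tilde d=s_{e_0}d$, $\tilde\theta_{j1}=0$, $\tilde\theta_{jk}=\theta_{jk}-\mu$ for $k\ge2$. It is used when $\tilde N=|\tilde d|=\sum_j(N-d_{j1})-N$ is positive, and gives $\tilde\mu=-\mu$. Here we put $e=e_0$.
\end{itemize}
In (b) and (c) one has $\tilde d=s_ed$ and $\tilde x_\beta=x_{s_e\beta}$.

\begin{Lemma}\label{lemroot}
The sum $\Sigma_\varphi$ is invariant under \textup{(a)}. If $(d|e)>0$, it is invariant under \textup{(b)}, and under \textup{(c)} it increases by
\begin{equation}\label{incr}
(\tilde N-N)\varphi(\mu)+\sum_j\sum_{k\ge2}d_{jk}\big[\varphi(\theta_{jk})-\varphi(\theta_{jk}-\mu)\big].
\end{equation}
\end{Lemma}
\begin{proof}
The first claim is clear. For the others, note that $s_{\tilde d}=s_es_ds_e$ and that $s_e$ permutes the positive real roots different from $e$. The root $s_de$ is negative and $s_{\tilde d}e$ is positive. It follows that $s_e$ maps $\mathcal R(d)\setminus\{e,-s_de\}$ bijectively onto $\mathcal R(\tilde d)$. The first term of \eqref{Sigma} thus changes by $-(d|e)\varphi(x_e)$. In case (b), $(d|e)=d_{j,k+1}-d_{jk}$, and the change is cancelled by that of the second term. In case (c), $(d|e)=N-\tilde N$ and $x_e=\mu$, and we get \eqref{incr}.
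\end{proof}

The next lemma follows the argument of \cite{CB1}.

\begin{Lemma}\label{lemA}
There are $N\times N$ matrices $A_1,\dots,A_n$, linear in $\theta$, with $\sum_jA_j=\mu$ and the following property. If $\theta_{j1},\dots,\theta_{jm_j}$ are distinct, then $A_j$ is diagonalizable with these eigenvalues and multiplicities $d_{jk}$.
\end{Lemma}
\begin{proof}
Orient the diagram towards its center. By Kac's theorem \cite{Kac}, this quiver has an indecomposable representation of dimension $d$. Its arrows are injective because $N>0$. We obtain flags $\Cb^N=F_{j1}\supset F_{j2}\supset\cdots$ with quotients of dimensions $d_{jk}$, such that any endomorphism $f$ preserving all of them is a scalar plus a nilpotent.

Let $A_j^0$ act by $\theta_{jk}$ on a fixed complement of $F_{j,k+1}$ in $F_{jk}$. We look for $A_j=A_j^0+B_j$ with $B_jF_{jk}\subset F_{j,k+1}$. The annihilator of all sums $\sum_jB_j$ under the trace form consists of the endomorphisms $f$ above. Now $\Tr f(\mu-\sum_jA_j^0)$ vanishes for nilpotent $f$ and for $f=1$. So the equation $\sum_jB_j=\mu-\sum_jA^0_j$ is solvable, and a solution can be chosen linear in $\theta$.
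\end{proof}

Consider the pair of equations
\begin{equation}\label{sv}
\partial H=H\sum_j\frac{A_j}{z-z_j},\qquad \bar\partial H=\sum_j\frac{A_j}{\bar z-\bar z_j}\,H,
\end{equation}
with the same matrices $A_j$ in both. Call $\theta$ \emph{non-resonant} if $\theta_{jk}-\theta_{jl}\notin\Zb$ for $k\ne l$. Put $\zeta=z-z_j$ near $z_j$. Near $\infty$, put $\zeta=1/z$ and $A_\infty=-\mu$. For non-resonant $\theta$, a single-valued solution of \eqref{sv} has the local form
\begin{equation}\label{loc}
H=\bar\Psi_j(\bar\zeta)\,C_j\,|\zeta|^{2A_j}\,\Psi_j(\zeta),\qquad j=1,\dots,n,\infty.
\end{equation}
Here $\Psi_j$ and $\bar\Psi_j$ are the Frobenius series of the two equations, equal to $1$ at $\zeta=0$. Single-valuedness forces the constant matrix $C_j$ to commute with $e^{2\pi iA_j}$, hence with $A_j$. Denote by $C_{jk}$ its block on the eigenspace of $\theta_{jk}$. Liouville's formula gives
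\begin{equation}\label{detH}
\det H=\det C_\infty\prod_j|z-z_j|^{2\Tr A_j},\qquad \prod_k\det C_{jk}=\det C_\infty\prod_{i\ne j}|z_i-z_j|^{2\Tr A_i}.
\end{equation}

We call $\theta$ \emph{admissible} if it is non-resonant and the holomorphic system $\Phi'=\Phi\sum_jA_j/(z-z_j)$ has irreducible monodromy. This is an open condition. We call $\theta$ \emph{generic} if $x_\beta\notin\mathbb R$ for all $\beta\in\mathfrak Q\setminus\Zb d$. Generic exponents are dense, and (a)--(c) preserve genericity.

\begin{Lemma}\label{lemH}
For admissible $\theta$, the system \eqref{sv} has an invertible single-valued solution $H$. It is unique up to a scalar and can be chosen locally analytic in $\theta$. If $\theta$ is generic, then $t\theta$ is admissible for all $t>0$, and the corresponding solutions can be normalized so that all $C_j$, $\Psi_j$, $\bar\Psi_j$ and $H$ tend to $1$ as $t\to0$.
\end{Lemma}
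\begin{proof}
Any solution is $\bar\Phi(\bar z)C\Phi(z)$, where $\Phi$ and $\bar\Phi$ are fundamental solutions of the two equations, equal to $1$ at a base point. Continuation around $z_j$ sends $\Phi$ to $M_j\Phi$ and $\bar\Phi$ to $\bar\Phi\bar M_j$. The solution is single-valued if and only if $CM_j=\bar M_j^{-1}C$ for all $j$. Both $M_j$ and $\bar M_j^{-1}$ are conjugate to $e^{2\pi iA_j}$, so the first claim follows from Katz's theorem and Schur's lemma.

Let $\theta$ be generic. Then $t\theta$ is non-resonant. A proper subrepresentation of the monodromy would have multiplicities $\beta$ with $0<|\beta|<N$, and taking determinants would give $tx_\beta\in\Zb$, which is excluded. Similarly, taking traces shows that the tuple $(A_j)$ is irreducible. For the residues $tA_j$, both $M_j$ and $\bar M_j^{-1}$ are $1+2\pi itA_j+O(t^2)$. If $\|C\|=1$, every limit point of $C$ therefore commutes with all $A_j$ and is scalar. After rescaling, $C\to1$. The Frobenius series tend to $1$, and so do $H$ and $C_j$.
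\end{proof}

\section{Middle convolution of single-valued solutions}\label{secmc}

In this section $\theta$ is generic, and $(A_j)$ is any diagonalizable tuple with the spectral data $(d,\theta)$ and $\sum_jA_j=\mu$. For small $t>0$, let $H$ be an invertible single-valued solution of \eqref{sv} with the residues $tA_j$. We assume that $\det C_{jk}$ and $\det C_\infty$ are differentiable in $t$. Our goal is to compute
\begin{equation}\label{defF}
\mathcal F=\sum_{j,k}\theta_{jk}\,\partial_t\log\det C_{jk}-\mu\,\partial_t\log\det C_\infty-4\sum_{i<j}\Tr (A_iA_j)\log|z_i-z_j|.
\end{equation}
It is unchanged when $H$ is multiplied by a scalar function of $t$.

Put $\gamma(x)=\Gamma(x)/\Gamma(1-x)$ and $\eta(x)=x\gamma(x)=\Gamma(1+x)/\Gamma(1-x)$. We need two classical integrals \cite{GS}, understood by analytic continuation in the exponents:
\begin{gather}
\frac1\pi\int|z'|^{2a-2}|z-z'|^{2b-2}\,d^2z'=\gamma(a)\gamma(b)\gamma(1-a-b)\,|z|^{2(a+b-1)},\label{beta}\\
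\frac1\pi\int|z|^{2a-2}e^{yz-\bar y\bar z}\,d^2z=\gamma(a)\,|y|^{-2a}.\label{four}
\end{gather}

Suppose that $N\ge2$ and all $\theta_{j1}=0$. By genericity, $\mu$ and all $\theta_{jk}$, $\theta_{jk}-\mu$ with $k\ge2$ are non-zero. Let $U=\bigoplus_j\operatorname{Im}A_j$, with projections $P_j$ on the summands, and let $\mathsf z=\sum_jz_jP_j$. Define $v\colon\Cb^N\to U$ by $v\xi=(A_j\xi)_j$, and let $u\colon U\to\Cb^N$ be the sum map. Then
\[
\sum_j\frac{A_j}{z-z_j}=u(z-\mathsf z)^{-1}v,\qquad uv=\mu,\qquad U=\operatorname{Im}v\oplus\ker u.
\]
Let $\tilde v\colon\ker u\to U$ be the inclusion and let $\tilde u=vu-\mu\colon U\to\ker u$. The middle convolution of $(A_j)$ is the tuple $\tilde A_j=\tilde uP_j\tilde v$. We have $\tilde u\tilde v=-\mu$, and $P_j\tilde v\tilde uP_j$ is the invertible operator $A_j-\mu$ on $\operatorname{Im}A_j$. Hence $(\tilde A_j)$ is diagonalizable, of size $\tilde N\ge1$, with the spectral data given by (c). For $i\ne j$ we have $P_i\tilde v\tilde uP_j=P_ivuP_j$, so that
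\begin{equation}\label{trace}
\Tr\tilde A_i\tilde A_j=\Tr A_iA_j.
\end{equation}

Introduce the $\operatorname{End}U$-valued function
\[
T(z)=(\bar z-\bar{\mathsf z})^{-1}vH(z)u(z-\mathsf z)^{-1}.
\]
Near $z_j$, split $H$ according to the blocks $C_{jk}$ in \eqref{loc}, extended by zero to the other eigenspaces. The block $C_{j1}$ gives a smooth contribution to $T$, because $A_jC_{j1}=C_{j1}A_j=0$. For $k\ge2$, the block $C_{jk}$ gives $|\zeta|^{2t\theta_{jk}-2}$ times a smooth function whose value at $\zeta=0$ is $\theta_{jk}C_{jk}$, acting on the $j$th summand of $U$.

We regard $T$ as a tempered distribution, defining $|\zeta|^{2a-2}$ by analytic continuation in $a$. No pole is met, since $t\theta_{jk}$ is small and non-zero. Each of the above contributions solves the equations below for $\zeta\ne0$, and the regularization respects the usual rule for differentiating $|\zeta|^{2a-2}\zeta$. Thus, as distributions,
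\begin{equation}\label{eqT}
\partial\big(T(z-\mathsf z)\big)=t\,Tvu,\qquad \bar\partial\big((\bar z-\bar{\mathsf z})T\big)=t\,vuT.
\end{equation}
At infinity, $T=|z|^{2t\mu-2}\big(vC_\infty u+O(|z|^{-1})\big)$. Since $\tilde uv=0$ and $u\tilde v=0$, multiplication by $\tilde u$ on the left or by $\tilde v$ on the right gains a factor $O(|z|^{-1})$ each. We can therefore define
\begin{equation}\label{conv}
\tilde H(z)=-\frac{t\,\eta(t\mu)}{\pi\mu}\int|z-z'|^{-2t\mu}\,\tilde u\,T(z')\,\tilde v\,d^2z'.
\end{equation}

\begin{Lemma}\label{lemconv}
For small $t$, $\tilde H$ is a single-valued solution of \eqref{sv} with the residues $t\tilde A_j$, and
\begin{equation}\label{blocks}
\det\tilde C_{jk}=\left(\frac{\eta(t\theta_{jk})}{\eta(t\theta_{jk}-t\mu)}\right)^{d_{jk}}\det C_{jk},\qquad k\ge2.
\end{equation}
\end{Lemma}
\begin{proof}
Let $\phi=|z|^{-2t\mu}$ and $K=\phi*\tilde uT$. By \eqref{eqT},
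\[
(\partial K)(z-\mathsf z)=\phi*\big(\tilde u\,(\partial T)(z-\mathsf z)\big)+\partial(z\phi)*\tilde uT=K(t\,vu-1)+(1-t\mu)K=t\,K\tilde v\tilde u.
\]
Multiplying by $(z-\mathsf z)^{-1}\tilde v$, we get the first equation \eqref{sv} for $\tilde H$. The second is symmetric.

Near $z_j$, subtract from $T$ the leading singular terms $|\zeta|^{2t\theta_{jk}-2}\theta_{jk}C_{jk}$, suitably cut off. For small $t$, the remainder contributes to \eqref{conv} a function which is H\"older continuous of order $\frac12$ near $z_j$. By \eqref{beta} with $a=t\theta_{jk}$ and $b=1-t\mu$, the $k$th subtracted term contributes a smooth function plus
\[
\frac{\eta(t\theta_{jk})}{\eta(t\theta_{jk}-t\mu)}\,\frac{\tilde u\,C_{jk}P_j\tilde v}{\theta_{jk}-\mu}\,|\zeta|^{2t(\theta_{jk}-\mu)}.
\]
Distinct small powers of $|\zeta|$ are linearly independent modulo $O(|\zeta|^{1/2})$. So the coefficient here is $\tilde C_{jk}$. The map $\tilde u$ identifies the $k$th eigenspaces of $A_j$ and $\tilde A_j$, and turns $\tilde uC_{jk}P_j\tilde v$ into $(\theta_{jk}-\mu)C_{jk}$. This proves \eqref{blocks}.
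\end{proof}

The matrix $\tilde C_\infty$ is not determined by local data. Its determinant is a determinant of periods, and we compute it by Fourier transform, the method used by Laumon \cite{Lau} for $\varepsilon$-factors.

\begin{Lemma}\label{leminf}
For small $t$,
\begin{equation}\label{Cinf}
\det\tilde C_\infty=\frac{\eta(t\mu)^{\tilde N-N}}{\det C_\infty}\prod_j\prod_{k\ge2}\eta(t\theta_{jk})^{d_{jk}}\det C_{jk}.
\end{equation}
In particular, $\tilde H$ is invertible.
\end{Lemma}
\begin{proof}
Let $\hat T(y)=\frac1\pi\int Te^{yz-\bar y\bar z}d^2z$. For $y\neq0$, the equations \eqref{eqT} become
\[
\partial_y\hat T=\hat T\Big(\mathsf z-\frac{t\,vu}y\Big),\qquad \partial_{\bar y}\hat T=-\Big(\bar{\mathsf z}+\frac{t\,vu}{\bar y}\Big)\hat T.
\]
Hence $D=|y|^{2tN\mu}e^{\bar y\Tr\bar{\mathsf z}-y\Tr\mathsf z}\det\hat T$ is a constant. We evaluate it at both ends.

As $y\to\infty$, the singularities of $T$ and \eqref{four} give
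\[
\hat T=\bigoplus_{j,\,k\ge2}e^{yz_j-\bar y\bar z_j}\,\frac{\eta(t\theta_{jk})}t\,|y|^{-2t\theta_{jk}}\,C_{jk}+O(|y|^{-1/2}).
\]
Therefore $D=\prod_{j,\,k\ge2}(\eta(t\theta_{jk})/t)^{d_{jk}}\det C_{jk}$.

As $y\to0$, the behavior of $T$ at infinity gives
\[
\hat T=\gamma(t\mu)|y|^{-2t\mu}\,vC_\infty u+T_0+O(|y|^{1/2}),\qquad \tilde uT_0\tilde v=\frac1\pi\int\tilde uT\tilde v\,d^2z,
\]
with a constant $T_0$. The point $y=0$ is a non-resonant regular singularity. As in \eqref{loc}, we have $\hat T=(1+O(\bar y))\,C\,|y|^{-2t\,vu}(1+O(y))$ with $C$ commuting with $vu$. Comparing the two expansions, we see that $C$ equals $\gamma(t\mu)vC_\infty u$ on $\operatorname{Im}v$ and $T_0$ on $\ker u$. Therefore
\[
D=\det C=\big(\eta(t\mu)/t\big)^N\det C_\infty\,\det T_0|_{\ker u}.
\]
Finally, letting $z\to\infty$ in \eqref{conv} gives $\tilde C_\infty=t\,\eta(t\mu)\,T_0|_{\ker u}$. As $\dim U=N+\tilde N$, the powers of $t$ cancel and \eqref{Cinf} follows.
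\end{proof}

We can now run Katz's algorithm. Put $\varphi_t(x)=t^{-1}\partial_t\log\big[G(1+tx)G(1-tx)\big]$. The formula for the logarithmic derivative of $G$ gives
\begin{equation}\label{etaG}
x\,\partial_t\log\eta(tx)=\varphi_t(x)+2x^2.
\end{equation}

\begin{Proposition}\label{propF}
For generic $\theta$ and small $t>0$, one has $\mathcal F=\Sigma_{\varphi_t}(d,\theta)$.
\end{Proposition}
\begin{proof}
The operation (a) is realized by $A_j\mapsto A_j+\lambda_j$ and $H\mapsto H\prod_j|z-z_j|^{2t\lambda_j}$. By \eqref{detH}, the first two terms of \eqref{defF} then change by
\[
4\sum_{i<j}\big(\lambda_i\Tr A_j+\lambda_j\Tr A_i+N\lambda_i\lambda_j\big)\log|z_i-z_j|,
\]
which is cancelled by the third. The operation (b) does not affect $\mathcal F$.

For (c), the determinants of $\tilde C_{jk}$ and $\tilde C_\infty$ are differentiable in $t$ by \eqref{blocks}, \eqref{Cinf} and \eqref{detH}. Substitute \eqref{trace}, \eqref{blocks} and \eqref{Cinf} into \eqref{defF}. The terms containing $C_{jk}$ and $C_\infty$ reproduce $\mathcal F$, and we find that $\tilde{\mathcal F}-\mathcal F$ is the expression \eqref{incr} with $\varphi(x)=x\,\partial_t\log\eta(tx)$. The expression \eqref{incr} vanishes for $\varphi(x)=x^2$, because $\sum_{j,\,k\ge2}d_{jk}=N+\tilde N$ and $\sum d_{jk}\theta_{jk}=N\mu$. By \eqref{etaG}, we may thus take $\varphi=\varphi_t$.

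We conclude by induction on the height of $d$. If $d=e_0$, then (a) makes all $A_j$ zero, and both sides vanish. Otherwise $(d|d)>0$ implies that $(d|e)>0$ for some simple root $e$. If $N=1$, we can take $e\ne e_0$. Apply (b), or (a) followed by (c). This lowers the height, and by Lemma~\ref{lemroot} both sides change by the same amount.
\end{proof}

\begin{Remark}\label{remtr}
By \eqref{trace}, the same induction computes $\Tr A_iA_j$ as a quadratic form in $\theta$ with rational coefficients. For $n=3$ one simply has $2\Tr A_1A_2=\Tr(\mu-A_3)^2-\Tr A_1^2-\Tr A_2^2$.
\end{Remark}

\section{Evaluation of the WZW action}\label{secwzw}

A smooth map $H\colon S^2\to\mathrm{GL}(N,\Cb)$ extends to a ball $B$. Define
\[
S(H)=\operatorname{Re}\left[-\frac1{2\pi}\int\Tr\big(H^{-1}\partial H\,H^{-1}\bar\partial H\big)d^2z+\frac i{12\pi}\int_B\Tr\big(H^{-1}dH\big)^3\right].
\]
The second term is defined modulo $2\pi i\Zb$ \cite{Wit}, so its real part is unambiguous. The functional $S$ is invariant under multiplication of $H$ by a constant matrix, and
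\begin{equation}\label{dS}
\delta S=\operatorname{Re}\frac1\pi\int\Tr\big(H^{-1}\delta H\;\bar\partial(H^{-1}\partial H)\big)d^2z.
\end{equation}

Fix a small $\ve>0$. Let $\ell(\zeta)$ be a smooth radial function which equals $\log|\zeta|^2$ for $|\zeta|\ge\ve$ and is constant near $0$. Then $\frac1\pi\int\dd\ell\,d^2\zeta=1$, and we put $I=\frac1\pi\int\ell\,\dd\ell\,d^2\zeta$. Let $H$ be the solution of Lemma~\ref{lemH}. Replacing $|\zeta|^{2A_j}$ by $e^{\ell A_j}$ in \eqref{loc} for $j=1,\dots,n,\infty$, we obtain a smooth map $H^\ve$ on the whole sphere.

\begin{Proposition}\label{propS}
For every admissible $\theta$,
\begin{equation}\label{action}
S(H^\ve)=\log\mathcal B(d,\theta)+\operatorname{Re}\bigg[2\sum_{i<j}\Tr(A_iA_j)\log|z_i-z_j|+\frac I2\sum_{j=1,\dots,n,\infty}\Tr A_j^2\bigg].
\end{equation}
\end{Proposition}
\begin{proof}
Let $\theta$ be generic and consider the exponents $t\theta$, $0<t\le1$. The matrix $\bar\partial\big((H^\ve)^{-1}\partial H^\ve\big)$ vanishes outside the discs $|\zeta|\le\ve$, and equals $t\Psi_j^{-1}A_j\Psi_j\,\dd\ell$ in the $j$th disc. Denoting $\partial_t$ by a dot, we get from \eqref{dS}
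\[
\dot S=\operatorname{Re}\sum_{j=1,\dots,n,\infty}\frac t\pi\int\Tr A_j\big(\bar\Psi_j^{-1}\dot{\bar\Psi}_j+C_j^{-1}\dot C_j+\ell A_j+\dot\Psi_j\Psi_j^{-1}\big)\,\dd\ell\,d^2\zeta.
\]
The first and last terms in parentheses are respectively antiholomorphic and holomorphic, and vanish at $\zeta=0$. They integrate to zero since $\ell$ is radial. This leaves
\[
\dot S=t\operatorname{Re}\bigg[\mathcal F+4\sum_{i<j}\Tr(A_iA_j)\log|z_i-z_j|+I\sum_{j=1,\dots,n,\infty}\Tr A_j^2\bigg].
\]
Both $\mathcal F$ and $\Sigma_{\varphi_t}$ are real-analytic in $t>0$, so Proposition~\ref{propF} holds for all $t>0$. By Lemma~\ref{lemH}, $S\to0$ as $t\to0$. Integration over $(0,1]$ gives \eqref{action} for generic $\theta$. The general case follows because $S(H^\ve)$ and $\mathcal B$ are continuous on the admissible set.
\end{proof}

\section{Determinant of the twisted Laplacian}\label{secdet}

We return to the unitary representation $\rho$. The number $\sum d_{jk}\vt_{jk}$ is an integer and $d$ is primitive. We can therefore choose exponents
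\begin{equation}\label{expo}
\theta_{jk}\in\vt_{jk}+\Zb_{\ge0}\qquad\text{such that}\quad\mu\in\Zb_{\ge1}.
\end{equation}
By Katz's theorem, the system of Lemma~\ref{lemA} has monodromy $\rho$, and $\theta$ is admissible. After conjugating all $A_j$, it has a fundamental solution $\Phi=z^\mu(1+O(z^{-1}))$ with unitary monodromy. Near $z_j$,
\[
\Phi=U_j\,\zeta^{\Theta_j}\,\Xi_j(\zeta),
\]
where $U_j$ is unitary, $\Theta_j$ is diagonal with the entries $\theta_{jk}$, and $\Xi_j=\Xi_j(0)\Psi_j$ is holomorphic and invertible. The flat metric is $h=\Phi^*\Phi$. The product $hH^{-1}$ is antiholomorphic, and the local forms show that it is regular at all $z_j$ and at $\infty$. So it is a constant matrix. Multiplying $H^\ve$ by this constant gives a smooth Hermitian metric $h^\ve$, equal to $\Xi_j^*e^{\ell\Theta_j}\Xi_j$ near $z_j$, with $S(h^\ve)=S(H^\ve)$.

Let $\mathcal P$ be the space of polynomial row vectors $f(z)$ of length $N$ and degree at most $\mu-2$, with the monomial basis declared orthonormal. Let $\mathsf J$ be the linear map which records, for each $j$ and each diagonal entry $\theta$ of $\Theta_j$, the first $\lfloor\theta\rfloor$ Taylor coefficients at $z_j$ of the corresponding component of $f\Xi_j^{-1}$. The form $f\Phi^{-1}dz$ is square integrable exactly when $\mathsf Jf=0$. Thus $\ker\mathsf J$ is the space of holomorphic automorphic forms of weight two for the dual of $\rho$. We will see that $\mathsf J$ is surjective, so this space has dimension
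\[
q=\sum_{j,k}d_{jk}\vt_{jk}-N.
\]
Choose an orthonormal basis $f_1,\dots,f_q$ of $\ker\mathsf J$ and define
\begin{equation}\label{Pet}
\Pet=\det(\mathsf J\mathsf J^*)\,\det\left(\frac1\pi\int f_a\,h^{-1}f_b^*\,d^2z\right)_{a,b=1}^q.
\end{equation}
If $q=0$, we can take $\theta=\vt$. Then $\mu=1$ and $\Pet=1$.

Let $\mathsf g=e^{2\sigma}|dz|^2$ be a conformal metric on $X$, smooth in the orbifold sense. That is, it is smooth and positive near $z_j$ in the coordinate $w$ with $w^{p_j}=\zeta$. For a Hermitian holomorphic orbifold bundle $E$, let $\Delta_E$ be the operator with the quadratic form $4\int|\bar\partial s|^2d^2z$. Let $E_\rho$ be the flat bundle whose holomorphic sections are the columns $s(z)$ with $\Phi s$ locally bounded. Its operator is the twisted Laplacian $\Delta_\rho$. The operator of the trivial line bundle $\cO$ is the scalar Laplacian $\Delta$.

Consider the line $\lambda(E)=\det H^0(E)\otimes\det H^0(\Omega^1\otimes E^*)$. Give sections their $L^2$ norm, and give a form $f\,dz$ the squared norm $\frac1{4\pi^2}\int|f|^2d^2z$. The latter is dual, under the residue pairing, to the $L^2$ norm on $H^1(E)$. For a given non-zero element $\mathsf s\in\lambda(E)$, put
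\[
Q(E)=\log\det{}'\Delta_E-\log\|\mathsf s\|^2,
\]
where $\det'$ is the zeta-regularized product of the non-zero eigenvalues. This is minus the logarithm of the squared Quillen norm of $\mathsf s$. We use three known properties of $Q$. They come from the anomaly and immersion formulas of Bismut \cite{Bis}, applied to the invariant part on a finite Galois cover; see \cite{Ma} for the orbifold formulation.

\begin{itemize}\itemsep=2pt
\item[(Q1)] \emph{Change of the metric $h$ of $E$.} Suppose that at each orbifold point either the isotropy group acts trivially on the fiber or $\delta h$ vanishes. Then
\[
\delta Q=\frac1\pi\int\Tr\big(h^{-1}\delta h\;\bar\partial(h^{-1}\partial h)\big)d^2z-\int\Tr(h^{-1}\delta h)\,d\nu.
\]
Here $\nu$ is $\frac1{4\pi}$ times the curvature form of $\mathsf g$, plus atoms of mass $\frac{p_j-1}{2p_j}$ at the orbifold points. On $\Cb$, it is the distribution $-\frac1\pi\dd\sigma$.

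\item[(Q2)] \emph{Change of $\mathsf g$.} Under $\mathsf g\mapsto e^{2u}\mathsf g$, the difference $Q(E_\rho)-NQ(\cO)$ increases by $\sum_jp_j\kappa_ju(z_j)$, where
\[
\kappa_j=\sum_kd_{jk}\vt_{jk}(1-\vt_{jk}).
\]
Indeed, the variation is $-2$ times the constant term of the relative heat trace weighted by $u$. The smooth terms cancel, and by \cite{Don} the point $z_j$ contributes $u(z_j)$ times
\begin{equation}\label{heat}
\frac1{p_j}\sum_{m=1}^{p_j-1}\frac{\Tr\rho(R_j^m)-N}{4\sin^2(\pi m/p_j)}=-\frac{p_j\kappa_j}2.
\end{equation}

\item[(Q3)] \emph{Locality.} Let $E'\subset E$ be an isometric isomorphism outside disjoint discs, and let it be an orthogonal sum of inclusions of line bundles in each disc, with quotients supported at the center. Choose a basis of sections of each quotient, and use it to identify $\lambda(E')$ with $\lambda(E)$ through the long exact sequence. Then $Q(E)-Q(E')$ is a sum over the discs and the summands. Each term depends only on $\mathsf g$ in the disc, on the pair of Hermitian line bundles there, and on the chosen basis.
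\end{itemize}
To obtain (Q3), factor the inclusion into steps whose quotient has a one-dimensional fiber. For each step, the immersion formula expresses the difference as terms supported at the center plus the integral of the Todd form against a Bott--Chern current. This current is constructed locally and vanishes where the inclusion is an isometry. The compatibility condition on the metrics required in \cite{Bis,Ma} can be met by changing them inside the disc, which has a local effect by the anomaly formula.

Let us first take $\mathsf g$ equal to $4|dw|^2/(1+|w|^2)^2$ near each $z_j$ and near $\infty$, where we set $p_\infty=1$. In the coordinate $\zeta$, its conformal factor at a point of order $p$ is $e^{2\sigma_p}$ with
\[
\sigma_p=\log\frac2p+\Big(\frac1p-1\Big)\log|\zeta|-\log\big(1+|\zeta|^{2/p}\big).
\]
Put $J_p=\frac1\pi\int\sigma_p\,\dd\ell\,d^2\zeta$. For smooth $f$, Green's formula gives
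\begin{equation}\label{green}
\int f\,d\nu=f(\infty)-\frac1\pi\int\sigma\,\dd f\,d^2z.
\end{equation}
Apply it to $f=\log\det h^\ve$. In the $j$th disc $\dd f=\Tr A_j\,\dd\ell$, and elsewhere $\dd f=0$. Near $\infty$ we have $\sigma=\sigma_1+\log|\zeta|^2$. The extra term cancels $f(\infty)=\ell(0)\Tr A_\infty$, because $\frac1\pi\int\log|\zeta|^2\dd\ell\,d^2\zeta=\ell(0)$. Integrating (Q1) from the standard metric on $\cO^N$ to $h^\ve$, we obtain
\begin{equation}\label{step1}
Q(\cO^N,h^\ve)-NQ(\cO)=S(h^\ve)+\sum_{j=1,\dots,n,\infty}J_{p_j}\Tr A_j.
\end{equation}
The determinant lines here carry the standard bases, so that $Q(\cO)=\log(\det'\Delta/\Area)$.

Next consider the inclusions
\[
\cO^N\supset E_0\subset E_\rho,\qquad E_0=\cO(-\mu\cdot\infty)^N.
\]
The metric of $E_0$ is $h^\ve$ near the points $z_j$ and $h$ elsewhere. In the frames $\Xi_j^{-1}$ and $\Psi_\infty^{-1}$, both inclusions split into copies of the following local model. Let $\theta=a/p$, with either $a\in\Zb_{\ge0}$, or $p=1$ and $a=-\mu$. The line bundle $L_0$ is generated by a section $\mathsf e$ with $|\mathsf e|^2=e^{\theta\ell}$. The line bundle $L_a$ is generated by $w^{-a}\mathsf e$, with $|\mathsf e|^2=|\zeta|^{2\theta}$. The quotient has the basis $\zeta^{-r}\mathsf e$, $1\le r\le\lfloor\theta\rfloor$, if $a\ge0$, and $\zeta^r\mathsf e$, $0\le r<\mu$, if $a=-\mu$. Write the contribution of this model to $Q(L_a)-Q(L_0)$, which is universal by (Q3), as
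\begin{equation}\label{defc}
\mathsf c_\ve(p,\theta)-\tfrac12\theta^2I-\theta J_p.
\end{equation}

\begin{Lemma}\label{lemc}
Let $\vt=\theta-\lfloor\theta\rfloor$. As $\ve\to0$,
\[
\mathsf c_\ve(p,\theta)\to\sum_{b=1}^{p\vt}\log\gamma\Big(\frac bp\Big)-p\vt(1-\vt)\log p+\vt\log2-\lfloor\theta\rfloor\log2\pi.
\]
\end{Lemma}
The proof is given in Appendix~\ref{app}.

It remains to identify the elements of the determinant lines. We have $H^0(E_0)=0$ and $H^0(\Omega^1\otimes E_0^*)=\mathcal P\,dz$. The residue at $\infty$ pairs $z^rdz$ with $\zeta^{r+1}$, and $\Psi_\infty$ acts unipotently on the quotient $\cO^N/E_0$. Hence the standard element of $\lambda(\cO^N)$ corresponds, up to sign, to the monomial basis of $\mathcal P$.

A holomorphic section of a flat unitary bundle is flat, so $H^0(E_\rho)=0$. The dual of the exact sequence for $E_0\subset E_\rho$ is then
\[
0\to H^0(\Omega^1\otimes E_\rho^*)\to\mathcal P\xrightarrow{\ \mathsf J\ }H^0(E_\rho/E_0)^*\to0.
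\]
In particular, $\mathsf J$ is surjective. The resulting element of $\lambda(E_\rho)$ is $\det(\mathsf J\mathsf J^*)^{1/2}f_1\wedge\dots\wedge f_q$, up to a phase. Therefore
\[
Q(E_\rho)=\log\det\Delta_\rho-\log\Pet+q\log4\pi.
\]

Now add the local terms \eqref{defc} to \eqref{step1} and insert \eqref{action}. The terms containing $I$ and $J_p$ cancel:
\[
Q(E_\rho)-NQ(\cO)=\log\mathcal B+2\sum_{i<j}\Tr(A_iA_j)\log|z_i-z_j|+\sum_{j,k}d_{jk}\mathsf c_\ve(p_j,\theta_{jk})+N\mathsf c_\ve(1,-\mu).
\]
Let $\ve\to0$. Since $\sum d_{jk}\vt_{jk}=N\mu-\sum d_{jk}\lfloor\theta_{jk}\rfloor=N+q$, the last two terms of Lemma~\ref{lemc} add up to $(N+q)\log4\pi$. Passing to an arbitrary metric by (Q2), we arrive at the following result.

\begin{Theorem}\label{thmdet}
Let $\rho$ be a non-trivial rigid irreducible unitary representation of $\Lambda$, with exponents chosen as in \eqref{expo}. Let $\mathsf g$ be any smooth conformal orbifold metric on $X$, equal to $r_j^2|dw|^2$ at $z_j$. Then
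\[
\det\Delta_\rho=\left(\frac{4\pi\det'\Delta}{\Area}\right)^N\Pet\cdot\,\mathcal B(d,\theta)\prod_{i<j}|z_i-z_j|^{2\Tr A_iA_j}\prod_j\left[\Big(\frac{r_j}{2p_j}\Big)^{p_j\kappa_j}\prod_k\prod_{b=1}^{p_j\vt_{jk}}\gamma\Big(\frac b{p_j}\Big)^{d_{jk}}\right].
\]
\end{Theorem}

\begin{Remark}
The constants can be tested on the spherical orbifold $(2,2,p)$. Take the two-dimensional representation with exponents $\vt$, $1-\vt$ at the point of order $p$. The duplication formula for $G$ gives $\mathcal B=2^{4\vt(1-\vt)-1}$. The theorem, applied to this representation and to the sign character, then reproduces the determinant of the inducing character on $S^2/\Zb_p$, which can be computed directly from spherical harmonics.
\end{Remark}

\section{The Selberg zeta function at $s=1$}\label{secsel}

Assume now that $\sum_j(1-1/p_j)>2$, so that $\Lambda$ is a cocompact Fuchsian group and $X$ carries the metric of curvature $-1$. Let $\xi$ be the coordinate in the Poincar\'e disc centered at a point above $z_j$, and write the uniformizing map as
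\[
z-z_j=c_j\xi^{p_j}+\cdots.
\]
Then $(r_j/2)^{p_j}=|c_j|^{-1}$. Consider the ratio
\[
\mathcal D(s)=\frac{\det(\Delta_\rho+s(s-1))}{Z(s,\rho)}\left(\frac{Z(s)}{\det(\Delta+s(s-1))}\right)^N.
\]
In the Selberg trace formula for the resolvent \cite{Fis,JSS}, the identity contributions to $\mathcal D'/\mathcal D$ cancel. The elliptic ones give
\[
\frac{\mathcal D'(s)}{\mathcal D(s)}=\sum_j\sum_{l\ge0}\frac1{s+l}\sum_{m=1}^{p_j-1}\frac{\Tr\rho(R_j^m)-N}{p_j}\,\frac{\sin\big((2l+1)\pi m/p_j\big)}{\sin(\pi m/p_j)}.
\]
An eigenvalue $e^{2\pi ia/p}$, $0\le a<p$, contributes to the sum over $m$ the number of integers in $[-l,l]$ congruent to $a$ modulo $p$, minus the number of those congruent to $0$. This difference is $p$-periodic in $l$, and equals $\mathbf 1_{l\ge p-a}-\mathbf 1_{l<a}$ for $0\le l<p$. Hence
\[
\mathcal D(s)=\prod_jp_j^{-p_j\kappa_j}\prod_k\prod_{l=0}^{p_j\vt_{jk}-1}\left[\frac{\Gamma\big((s+l)/p_j\big)}{\Gamma\big((s+p_j-1-l)/p_j\big)}\right]^{d_{jk}}.
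\]
The constant factor is fixed by the asymptotics $\mathcal D(s)\sim\prod_js^{-p_j\kappa_j}$ as $s\to+\infty$, which follows from \eqref{heat}. At $s=1$, the product over $l$ of the ratios in brackets equals $\Gamma(1-\vt_{jk})\prod_{b=1}^{p_j\vt_{jk}}\gamma(b/p_j)$. On the other hand,
\[
\mathcal D(1)=\frac{\det\Delta_\rho}{Z(1,\rho)}\left(\frac{Z'(1)}{\det'\Delta}\right)^N.
\]
When this is compared with Theorem~\ref{thmdet}, the products of $\gamma(b/p_j)$ and the powers of $p_j$ cancel. We have proved our main result.

\begin{Theorem}\label{thmZ}
Let $\Lambda$ be a cocompact Fuchsian group of genus zero, and let $\rho\colon\Lambda\to\mathrm U(N)$ be non-trivial, irreducible and rigid. For any exponents $\theta$ satisfying \eqref{expo},
\begin{equation}\label{main}
Z(1,\rho)=\left(\frac{4\pi Z'(1)}{\Area}\right)^N\Pet\cdot\,\mathcal B(d,\theta)\;\frac{\prod_{i<j}|z_i-z_j|^{2\Tr A_iA_j}}{\prod_j|c_j|^{\kappa_j}\prod_{j,k}\Gamma(1-\vt_{jk})^{d_{jk}}}.
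\end{equation}
Here $\mathcal B$ is the Barnes product \eqref{Barnes}, $\Pet$ is the determinant \eqref{Pet}, and $\Tr A_iA_j$ is given by Remark~\ref{remtr}. If $\sum d_{jk}\vt_{jk}=N$, one can take $\theta=\vt$ and $\Pet=1$.
\end{Theorem}

\section{Triangle groups and hypergeometric representations}\label{sechyp}

For $n=3$ the remaining ingredients of \eqref{main} are explicit. The value $Z'(1)$ is given in closed form by the determinant of \cite{Ka1} and the trace formula. Put $K_1^{p_1}=\big|(z_1-z_2)(z_1-z_3)/\big((z_2-z_3)c_1\big)\big|$, and define $K_2$, $K_3$ symmetrically. These are the normalization constants of the Schwarz triangle map, and they are known \cite{ZZ,KRS}:
\begin{equation}\label{Kj}
K_1^2=\eta\Big(\frac1{p_1}\Big)^{-2}\prod_{\pm,\pm}\gamma\Big(\frac12+\frac1{2p_1}\pm\frac1{2p_2}\pm\frac1{2p_3}\Big).
\end{equation}
If $q=0$ and $\theta=\vt$, Remark~\ref{remtr} gives $2\Tr A_1A_2=\kappa_1+\kappa_2-\kappa_3$. The positions $z_j$ then drop out of \eqref{main}.

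\begin{Corollary}\label{cortri}
Let $\rho$ be a rigid irreducible unitary representation of a cocompact triangle group, with $\sum d_{jk}\vt_{jk}=N$. Then
\begin{equation}\label{tri}
Z(1,\rho)=\left(\frac{2Z'(1)}{1-\frac1{p_1}-\frac1{p_2}-\frac1{p_3}}\right)^N\mathcal B(d,\vt)\,\frac{K_1^{p_1\kappa_1}K_2^{p_2\kappa_2}K_3^{p_3\kappa_3}}{\prod_{j,k}\Gamma(1-\vt_{jk})^{d_{jk}}}.
\end{equation}
\end{Corollary}

Let us write out $\mathcal B$ for the multiplicities $(1^N)$, $(1^N)$, $(N-1,1)$. Denote the exponents at the three points by $a_k$, by $b_l$, and by $c$, $c'$, where $c$ has multiplicity $N-1$. Put $x_{kl}=\mu-a_k-b_l-c$. The operations (a) and (c) lower $N$ by one. They remove $a_1$ and $b_1$ and preserve the numbers $x_{kl}$ with $k,l\ge2$. The resulting zero multiplicities are moved to the ends of their rows by (b), where they do not contribute to \eqref{Sigma}. By Lemma~\ref{lemroot} and induction on $N$,
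\[
\Sigma_\varphi=\sum_{k,l}\varphi(x_{kl})-\sum_{k<l}\big[\varphi(a_k-a_l)+\varphi(b_k-b_l)\big]-\varphi(c-c').
\]
In the setting of Corollary~\ref{cortri} we have $\mu=1$, and therefore
\begin{equation}\label{hyp}
\mathcal B=\frac{\prod_{k,l}\big|G(a_k+b_l+c)\,G(2-a_k-b_l-c)\big|}{G(1+c-c')\,G(1-c+c')\prod_{k\ne l}G(1+a_k-a_l)\,G(1+b_k-b_l)}.
\end{equation}

The case $c=0$ is the monodromy of the hypergeometric function ${}_NF_{N-1}$, whose unitarity is decided by the interlacing criterion of \cite{BH}. Here the hypothesis of Corollary~\ref{cortri} is no restriction. Indeed, $q(\rho)+q(\bar\rho)$ is the total number of local eigenvalues different from $1$, minus $2N$. It is at most $1$, so one of the two terms vanishes. Since $Z(1,\rho)=Z(1,\bar\rho)$, the formulas \eqref{Kj}--\eqref{hyp} evaluate $Z(1,\rho)$ for every irreducible unitary hypergeometric representation of a cocompact triangle group.

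As an example with $c\neq0$, take $(p_1,p_2,p_3)=(3,7,2)$. This group is arithmetic \cite{Tak}. The two non-trivial Galois conjugates $\rho_2$, $\rho_3$ of its adjoint representation are faithful and have dense image in $\mathrm{SO}(3)$. The exponents of $\rho_m$ are
\[
a=\big(0,\tfrac13,\tfrac23\big),\qquad b=\big(0,\tfrac m7,1-\tfrac m7\big),\qquad c=\tfrac12,\qquad c'=0.
\]
Their sum, with multiplicities, is $3$. With $\mathcal B$ given by \eqref{hyp}, we obtain
\[
Z(1,\rho_m)=\big(84\,Z'(1)\big)^3\,\frac{\sqrt3\,\sin(\pi m/7)}{2\pi^3}\,K_1^{4/3}K_2^{2m(7-m)/7}K_3\;\mathcal B,\qquad m=2,3.
\]

\appendix
\section{Local constants from the round sphere}\label{app}

Here we prove Lemma~\ref{lemc}. By (Q3), the constant $\mathsf c_\ve(p,\theta)$ can be computed on any orbifold containing the local model. We take the quotient of the round unit sphere by $\Zb_p$, with the global coordinate $\zeta=w^p$. Let $L_a$ be the line bundle whose sections may have a pole of order $a$ at $w=0$. Its standard metric is
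\[
|\mathsf e|^2=\exp\big(\theta\log|\zeta|^2-a\chi\big),\qquad \chi=\log(1+|w|^2).
\]
We write $Q(L_a)$ for this metric and the element of $\lambda(L_a)$ that corresponds to $1\in\lambda(\cO)$.

Multiply $\chi$ by a cutoff at the scale $|w|\sim\ve^{1/p}$ to get a function $\chi_\ve$ vanishing for $|\zeta|\le\ve$. Then $\chi_\ve-\chi$ has shrinking support and bounded second derivatives in $w$. By (Q1), replacing $\chi$ by $\chi_\ve$ changes $Q(L_a)$ by $o(1)$. Equip $\cO$ with the metric $e^V$, where $V=\theta\ell-a\chi_\ve$. The two metrics now agree for $|\zeta|\ge\ve$, and form the local model inside. Since $V(\infty)=0$, (Q1) and \eqref{green} give
\begin{align*}
Q(\cO,e^V)-Q(\cO)&=\frac1{2\pi}\int V\dd V\,d^2\zeta+\frac1\pi\int\sigma_p\,\dd V\,d^2\zeta\\
&=\frac{\theta^2I}2+\frac{a^2}{2p}+\theta J_p+\theta-\theta\log\frac2p+o(1).
\end{align*}
To evaluate the limits we used the variable $\tau=|w|^2/(1+|w|^2)$, in which $\frac1\pi\dd\chi\,d^2\zeta$ becomes $d\tau/p$. Outside the small disc $V$ tends to $a\log\tau$, and $\int_0^1\sigma_p\,d\tau=\log\frac2p-1$. Comparing with \eqref{defc}, we find
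\begin{equation}\label{climit}
\lim_{\ve\to0}\mathsf c_\ve(p,\theta)=Q(L_a)-Q(\cO)-\frac{a(a+2)}{2p}+\theta\log\frac2p.
\end{equation}

Let $a\ge0$ and $a'=a+1$. The eigenvalues on $L_a$ are $k(k+a')$, $k\ge0$. On the sphere, the $k$th eigenspace has the rotation weights $-k,\dots,k+a$. Its invariant part has dimension
\[
M_a(k)=\Big\lfloor\frac kp\Big\rfloor+\Big\lfloor\frac{k+a}p\Big\rfloor+1.
\]
This function of $k\in\Zb$ satisfies $M_a(-k-a')=-M_a(k)$. Write
\[
\big(k(k+a')\big)^{-s}=\tfrac12\big[k^{-2s}+(k+a')^{-2s}\big]-\tfrac12\big[k^{-s}-(k+a')^{-s}\big]^2.
\]
As $M_a(k)=2k/p+O(1)$, the last term contributes $-s\,a'^2/(2p)+O(s^2)$ to the spectral zeta function. Consequently,
\[
\log\det{}'\Delta_{L_a}=-\frac d{ds}\Big|_{s=0}\sum_{l\ge1}\frac{M_a(l)-M_a(-l)}{l^s}+\sum_{l=1}^{a'}M_a(-l)\log l+\frac{a'^2}{2p}.
\]
The holomorphic sections $w^{-i}\mathsf e$, with $i\in p\Zb\cap[0,a]$, are orthogonal and have squared norms $\frac{4\pi}p\,i!\,(a-i)!/a'!$. In the product of these numbers, the factor $l\in[1,a']$ of the factorials occurs to the total power $M_a(-l)$. Thus the finite sum cancels in $Q(L_a)$:
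\begin{equation}\label{QLa}
Q(L_a)=-\frac d{ds}\Big|_{s=0}\sum_{l\ge1}\frac{M_a(l)-M_a(-l)}{l^s}+\frac{a'^2}{2p}-\big(\lfloor\theta\rfloor+1\big)\log\frac{4\pi}p.
\end{equation}

The difference $M_a(\pm l)-M_0(\pm l)$ counts the integers $b\in[1,a]$ with $b\equiv\mp l \pmod p$. A full period of values of $b$ contributes nothing to the series in \eqref{QLa}. By Lerch's formula for the derivative of the Hurwitz zeta function,
\[
Q(L_a)-Q(\cO)=\sum_{b=1}^{p\vt}\Big[\log\gamma\Big(\frac bp\Big)+\Big(\frac{2b}p-1\Big)\log p\Big]+\frac{a(a+2)}{2p}-\lfloor\theta\rfloor\log\frac{4\pi}p.
\]
Substitution into \eqref{climit} proves the lemma for $a\ge0$.

For $p=1$, the formula \eqref{QLa} reads
\[
Q(L_a)=-4\zeta_R'(-1)+\tfrac12(a+1)^2-(a+1)\log4\pi,
\]
where $\zeta_R$ is the Riemann zeta function. The same computation applies to $a=-1$. For $a=-\mu\le-2$, the non-zero spectrum is that of $L_{\mu-2}$ by Serre duality. The element of $\lambda(L_{-\mu})$ is the wedge product of the forms $\zeta^{-i}d\zeta$, $2\le i\le\mu$. Their squared norms are those of the sections of $L_{\mu-2}$, with $4\pi$ replaced by $1/4\pi$. So the last formula holds for all $a\in\Zb$, and \eqref{climit} gives the limit $-a\log2\pi$. This completes the proof of Lemma~\ref{lemc}. \qed

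\begin{thebibliography}{99}\small\itemsep=0pt
\bibitem{BHS} Belavin V., Haraoka Y., Santachiara R., Rigid Fuchsian systems in 2-dimensional conformal field theories, \emph{Comm. Math. Phys.} \textbf{365} (2019), 17--60.
\bibitem{BH} Beukers F., Heckman G., Monodromy for the hypergeometric function ${}_nF_{n-1}$, \emph{Invent. Math.} \textbf{95} (1989), 325--354.
\bibitem{Bis} Bismut J.-M., Equivariant immersions and Quillen metrics, \emph{J. Differential Geom.} \textbf{41} (1995), 53--157.
\bibitem{CB1} Crawley-Boevey W., On matrices in prescribed conjugacy classes with no common invariant subspace and sum zero, \emph{Duke Math. J.} \textbf{118} (2003), 339--352.
\bibitem{CB2} Crawley-Boevey W., Indecomposable parabolic bundles and the existence of matrices in prescribed conjugacy class closures with product equal to the identity, \emph{Publ. Math. IH\'ES} \textbf{100} (2004), 171--207.
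\bibitem{DR} Dettweiler M., Reiter S., An algorithm of Katz and its application to the inverse Galois problem, \emph{J. Symbolic Comput.} \textbf{30} (2000), 761--798.
\bibitem{Don} Donnelly H., Spectrum and the fixed point sets of isometries.~I, \emph{Math. Ann.} \textbf{224} (1976), 161--170.
\bibitem{Fay} Fay J., Kernel functions, analytic torsion, and moduli spaces, \emph{Mem. Amer. Math. Soc.} \textbf{96} (1992), no.~464.
\bibitem{Fis} Fischer J., An approach to the Selberg trace formula via the Selberg zeta-function, \emph{Lecture Notes in Math.}, Vol.~1253, Springer, 1987.
\bibitem{FP} Freixas i Montplet G., von Pippich A.-M., Riemann--Roch isometries in the non-compact orbifold setting, \emph{J. Eur. Math. Soc.} \textbf{22} (2020), 3491--3564.
\bibitem{GIL} Gavrylenko P., Iorgov N., Lisovyy O., Higher-rank isomonodromic deformations and $W$-algebras, \emph{Lett. Math. Phys.} \textbf{110} (2020), 327--364.
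\bibitem{GS} Gelfand I.M., Shilov G.E., Generalized functions, Vol.~1, Academic Press, 1964.
\bibitem{Jo} Jorgenson J., Analytic torsion for line bundles on Riemann surfaces, \emph{Duke Math. J.} \textbf{62} (1991), 527--549.
\bibitem{JSS} Jorgenson J., Smajlovi\'c L., Spilioti P., Determinants of twisted Laplacians and the twisted Selberg zeta function, arXiv:2512.16681.
\bibitem{Kac} Kac V.G., Infinite root systems, representations of graphs and invariant theory, \emph{Invent. Math.} \textbf{56} (1980), 57--92.
\bibitem{Ka1} Kalvin V., Determinants of Laplacians for constant curvature metrics with three conical singularities on 2-sphere, \emph{Calc. Var. Partial Differential Equations} \textbf{62} (2023), 59, arXiv:2112.02771.
\bibitem{Ka2} Kalvin V., Spectral determinants of the Bolza surface and the Klein quartic, arXiv:2608.01611.
\bibitem{Katz} Katz N.M., Rigid local systems, \emph{Ann. of Math. Stud.}, Vol.~139, Princeton University Press, 1996.
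\bibitem{KRS} Kraus D., Roth O., Sugawa T., Metrics with conical singularities on the sphere and sharp extensions of the theorems of Landau and Schottky, \emph{Math. Z.} \textbf{267} (2011), 851--868.
\bibitem{Lau} Laumon G., Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil, \emph{Publ. Math. IH\'ES} \textbf{65} (1987), 131--210.
\bibitem{Ma} Ma X., Orbifolds and analytic torsions, \emph{Trans. Amer. Math. Soc.} \textbf{357} (2005), 2205--2233.
\bibitem{MT} Meneses C., Takhtajan L.A., Logarithmic connections, WZNW action, and moduli of parabolic bundles on the sphere, \emph{Comm. Math. Phys.} \textbf{387} (2021), 649--680.
\bibitem{Osh} Oshima T., Fractional calculus of Weyl algebra and Fuchsian differential equations, \emph{MSJ Memoirs}, Vol.~28, Mathematical Society of Japan, 2012.
\bibitem{PW} Polyakov A.M., Wiegmann P.B., Theory of nonabelian Goldstone bosons in two dimensions, \emph{Phys. Lett.~B} \textbf{131} (1983), 121--126.
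\bibitem{RS} Ray D.B., Singer I.M., Analytic torsion for complex manifolds, \emph{Ann. of Math.} \textbf{98} (1973), 154--177.
\bibitem{Tak} Takeuchi K., Arithmetic triangle groups, \emph{J. Math. Soc. Japan} \textbf{29} (1977), 91--106.
\bibitem{TZ} Takhtajan L.A., Zograf P.G., The first Chern form on moduli of parabolic bundles, \emph{Math. Ann.} \textbf{341} (2008), 113--135.
\bibitem{Wit} Witten E., Non-abelian bosonization in two dimensions, \emph{Comm. Math. Phys.} \textbf{92} (1984), 455--472.
\bibitem{ZZ} Zamolodchikov A.B., Zamolodchikov Al.B., Conformal bootstrap in Liouville field theory, \emph{Nuclear Phys.~B} \textbf{477} (1996), 577--605.
\end{thebibliography}

\end{document}
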